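\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}

\title[Uniqueness of blow-ups at stagnation points]{Logarithmic decay and uniqueness of blow-ups at stagnation points for the Bernoulli problem with gravity in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
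We prove that the blow-up is unique at every stagnation point of the three-dimensional one-phase Bernoulli problem with gravity, provided the free surface is a Lipschitz graph and the gradient obeys the usual Bernstein bound. Nothing is assumed about the blow-up: it need not be integrable, and it may be singular along rays, where it is modelled on the unstable $120^\circ$ corner of Stokes. Nor do we assume that the solution is singular near these rays. The result follows from a one-sided inequality of (log-)epiperimetric type, whose proof shows that rounding off a Stokes corner always lowers the energy. For the Stokes wedge we obtain a power rate of convergence.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove an inequality of (log-)epiperimetric type at every Lipschitz cone of the three-dimensional free boundary problem
\begin{equation}\label{e:main}
\Delta u=0\quad\text{in }\Omega_u:=\{u>0\},\qquad |\nabla u|^2=-x_2\quad\text{on }\de\Omega_u .
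\end{equation}
We first fix the class of solutions. Points of $\R^3$ are written $X=(x,y)$ with $x=(x_1,x_2)$, where $x_2$ is the height and $x_1,y$ are horizontal. In $\R^2$ the variable $y$ is absent.

\begin{definition}[Waves]\label{d:wave}
Let $n\in\{2,3\}$, and let $B$ be $\R^n$ or a ball centered at $0$. A continuous function $u\ge0$ is a \emph{wave} in $B$, with constant $M$, if:
\begin{itemize}
\item[(i)] $\Omega_u=\{x_2<\eta_u\}\cap B$, where $\eta_u\le0$ is an $M$-Lipschitz function of the horizontal variables;
\item[(ii)] $u$ is a classical solution of \eqref{e:main} in $\{x_2<0\}$;
\item[(iii)] $|\nabla u|^2\le M|x_2|$ in $\Omega_u$.
\end{itemize}
The points of $\de\Omega_u\cap\{x_2=0\}$ are the \emph{stagnation points}. A \emph{cone} is a $\frac32$-homogeneous wave in $\R^n$.
\end{definition}

Write $z=-x_2+ix_1=re^{i\theta}$. The only planar cone is the \emph{Stokes corner}
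$$
v:=\tfrac{\sqrt2}{3}\,r^{3/2}\cos\tfrac{3\theta}{2}\quad\text{in }K:=\{|\theta|<\pi/3\},\qquad v:=0\quad\text{elsewhere}.
$$
Regarded as a function on $\R^3$, and up to rotations about the vertical axis, we call it the \emph{Stokes wedge}. Blow-ups at the origin are the limits of $u_\rho(X):=\rho^{-3/2}u(\rho X)$ as $\rho\to0$, and the \emph{Weiss energy} is
$$
W(u,\rho):=\rho^{-n-1}\int_{B_\rho\cap\Omega_u}\big(|\nabla u|^2-x_2\big)-\tfrac32\,\rho^{-n-2}\int_{\de B_\rho}u^2 .
$$
It is nondecreasing in $\rho$, and it equals a constant $W(b)$ on a cone $b$. Our first theorem bounds the energy in excess of a cone by the energy dissipated across one annulus.

\begin{theorem}[One-sided (log-)epiperimetric inequality]\label{t:epi}
Let $b$ be a cone in $\R^3$ and let $M>0$. There are $\delta_0,C>0$ and $\gamma\in[0,1)$ with the following property. If $u$ is a wave in $B_5$ with constant $M$, and $|u-b|+|\eta_u-\eta_b|\le\delta_0$ in $B_5$, then
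\begin{equation}\label{e:epi}
\big(W(u,1)-W(b)\big)_+^{1+\gamma}\le C\,\big(W(u,4)-W(u,\tfrac14)\big).
\end{equation}
If $b$ is the Stokes wedge, then \eqref{e:epi} holds with $\gamma=0$.
\end{theorem}

Inequalities of this kind go back to Simon \cite{Si83}, who combined a Lyapunov--Schmidt reduction with the \L ojasiewicz inequality. Logarithmic epiperimetric inequalities appear in \cite{CSV} for the obstacle problem. For cones with an isolated singularity they were proved by Engelstein, Spolaor and Velichkov for the area \cite{ESV1} and for the Alt--Caffarelli functional \cite{ESV2}. The closest result to ours is due to Carducci and Velichkov \cite{CV}. They treat non-minimizing solutions of the one-phase problem without gravity, again at cones with an isolated singularity, and like them we estimate the decay of the energy directly instead of building a competitor.

When the link of the cone is singular there is no general theory. For minimal submanifolds, results are available for particular cones: see for instance Simon \cite{Si93,Si94} and Sz\'ekelyhidi \cite{Sz} for cylinders, and Li \cite{Li} for immersed special Legendrian links. In Theorem \ref{t:epi} the link may have corners, the cone need not be integrable, and $u$ may be smooth near the singular rays of $b$.

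As a consequence we obtain uniqueness of the blow-up at all stagnation points.

\begin{theorem}[Uniqueness of the blow-up]\label{t:uniq}
Let $u$ be a wave in $B_1\subset\R^3$ and let $0$ be a stagnation point. Then $u$ has a unique blow-up $b$ at $0$, and $b$ is a cone. Moreover there are $C>0$ and $\gamma\in(0,1)$ such that, for $\rho$ small,
\begin{equation}\label{e:rate}
\|u_\rho-b\|_{L^2(\de B_1)}\le C\,|\log\rho|^{\frac{\gamma-1}{2\gamma}} .
\end{equation}
If $b$ is the Stokes wedge, the right-hand side can be replaced by $C\rho^\alpha$ for some $\alpha>0$.
\end{theorem}

In the plane, $u$ is the stream function of a steady gravity water wave, and the identification of the blow-up is the Stokes conjecture, proved by Amick, Fraenkel and Toland \cite{AFT} and by Plotnikov \cite{Pl}. Varvaruca and Weiss \cite{VW} studied \eqref{e:main} in every dimension under the bound (iii), and proved the monotonicity of $W$ and the homogeneity of blow-ups. In the plane, uniqueness then follows because there is only one cone. In $\R^3$ the wedge can rotate, there are other cones (a circular one, for example), and we know of no classification. To our knowledge Theorem \ref{t:uniq} is new even when one blow-up is the wedge.

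\begin{corollary}[Shape of the surface]\label{c:surface}
In the setting of Theorem \ref{t:uniq}, the rescaled surfaces $\rho^{-1}\eta_u(\rho\,\cdot)$ converge locally uniformly as $\rho\to0$. Other stagnation points can approach the origin only along finitely many directions.
\end{corollary}

\begin{remark}
For $n=3$, problem \eqref{e:main} is the scalar problem of \cite{VW}; it is not the system of three-dimensional Euler equations with a free surface. Overhanging surfaces and dimensions $n\ge4$ are not covered by our argument.
\end{remark}

\subsection{Idea of the proof of Theorem \ref{t:epi}}
The link of $b$ has finitely many corners. A Lyapunov--Schmidt reduction \emph{which keeps the corners sharp} gives an analytic family $N_p$ of approximate cones, with energy $g(p)$ and error $f(p)$. We write $u$ as a graph of size $\eps$ over some $N_p$, outside thin tubes around the singular rays. The \L ojasiewicz inequality takes care of $g$, so the problem is the energy in the tubes, where we have no description of $u$.

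The Stokes corner has the oscillating Jacobi fields $\re(Ar^{i\beta})\cosh\beta\theta$ found by Longuet-Higgins and Fox \cite{LF}. As in \cite{Si93}, we test the equation with the dilation of the cross-section. We find that a tube of radius $\lambda$ contributes to the energy
$$
-c\,|A|^2\eps^2+O(\lambda^5),
$$
where $\eps A$ is the amplitude of the oscillation that it produces outside. The error $\lambda^5$ could dominate only if some planar solution approached the corner very fast, and we exclude this by a Liouville theorem (Proposition \ref{p:liouville}). Hence either the oscillation is present and lowers the energy, or $\eps$ is controlled by the dissipation. This is why \eqref{e:epi} is one-sided.

\subsection{Organization of the paper}
Section \ref{s:epi} contains the Liouville theorem and the proof of Theorem \ref{t:epi}. Theorem \ref{t:uniq} and Corollary \ref{c:surface} are deduced in Section \ref{s:uniq}. The family $N_p$ is constructed in the appendix.

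\section{The one-sided inequality via the oscillation of the Stokes corner}\label{s:epi}

We first collect the identities and the linear theory that we need, and describe the cones. We then prove two auxiliary results, one in the plane and one in finite dimension, and finally Theorem \ref{t:epi}.

\subsection{Preliminaries}

\subsubsection*{Compactness}
A one-phase free boundary which is a Lipschitz graph is smooth wherever the Bernoulli coefficient is smooth and positive, with uniform estimates \cite{Ca,DS,KN}. So a wave satisfies scale-invariant estimates of every order, up to the surface, in the balls $B_{|x_2|/2}(X)$. It follows that if $u_j$ are waves with constant $M$ in balls exhausting $\R^n$, and $\eta_{u_j}(0)$ is bounded, then along a subsequence $u_j$ and $\eta_{u_j}$ converge locally uniformly. The convergence of $u_j$ is strong in $H^1_{\rm loc}$, and smooth up to the surface in $\{x_2<0\}$. The limit is either a wave or the trivial pair $u\equiv0$, $\eta\equiv0$.

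\subsubsection*{Identities}
From now on $\rho=|X|$, $e:=|\nabla u|^2-x_2$, and $Y$ is the generator of the rotations about the vertical axis. We set
$$
Ru:=X\cdot\nabla u-\tfrac32u,\qquad Zu:=x\cdot\nabla_xu-\tfrac32u,\qquad Su:=Y\cdot\nabla u,
$$
so that $y\,\de_yu=Ru-Zu$. The failure of $u$ to solve \eqref{e:main} is measured by
$$
\langle\cE(u),\psi\rangle:=\int_{\Omega_u}\psi\,\Delta u+\int_{\de\Omega_u}\psi\,\frac{|\nabla u|^2+x_2}{2|\nabla u|}.
$$
In $\R^3$ one computes
\begin{gather*}
\dv(e\,x-2Zu\,\nabla u)=3e+2(\de_yu)^2-2Zu\,\Delta u,\\
\dv(e\,X-2Ru\,\nabla u)=4e-2Ru\,\Delta u,\qquad \dv(e\,Y-2Su\,\nabla u)=-2Su\,\Delta u.
\end{gather*}
For a test function $\varphi$, the divergence theorem then gives
\begin{align}
P_\varphi(u)&:=\int_{\Omega_u}(3\varphi+x\cdot\nabla_x\varphi)\,e+2\varphi(\de_yu)^2-2Zu\,\nabla u\cdot\nabla\varphi=2\langle\cE(u),\varphi Zu\rangle,\label{e:poho}\\
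I_\varphi(u)&:=\int_{\Omega_u}(e\,Y-2Su\,\nabla u)\cdot\nabla\varphi=2\langle\cE(u),\varphi Su\rangle.\label{e:rot}
\end{align}
Stagnation points give no contribution, as one sees by cutting off in $x_2$ and using (iii). In particular $P_\varphi$ and $I_\varphi$ vanish on waves. In the same way, a wave in $\R^3$ satisfies
\begin{equation}\label{e:slice}
4W(u,1)=\int_{\de B_1\cap\Omega_u}|\nabla_Tu|^2-\tfrac{15}4u^2-x_2-(Ru)^2,
\end{equation}
where $\nabla_T$ is the gradient along spheres. We also recall from \cite{VW} that
\begin{equation}\label{e:weiss}
\frac{d}{d\rho}W(u,\rho)=2\rho^{-n-3}\int_{\de B_\rho}(Ru)^2 .
\end{equation}
Hence blow-ups are homogeneous, and $W(u,0^+)$ is the integral of $-x_2$ over the part of $B_1$ lying below any limit surface.

\subsubsection*{Graphs and Jacobi fields}
Let $N$ solve \eqref{e:main} near its free surface, and let $\mathbf n$ be the outer normal. The linearization of $\cE$ at $N$ is
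$$
L_Nw:=(\Delta w,\ \de_{\mathbf n}w-qw),\qquad q:=\frac{\de_{\mathbf n}(|\nabla N|^2+x_2)}{2|\nabla N|^2}.
$$
It is symmetric for the pairing $\langle L_Nw,\psi\rangle:=\int_{\Omega_N}\psi\Delta w-\int_{\de\Omega_N}\psi(\de_{\mathbf n}w-qw)$. Solutions of $L_Nw=0$ are \emph{Jacobi fields}. Where $N$ solves \eqref{e:main}, the symmetries of the problem give the Jacobi fields $RN$, $SN$ and $\de_1N$.

Suppose $\de_2N<0$. We say that $u$ is a \emph{graph over $N$ with profile $w$} in some region if, with $h:=-w/\de_2N$, the map $\Phi(X):=X+h(X)\mathbf e_2$ parametrizes $\overline\Omega_u$ by $\overline\Omega_N$ there and $u\circ\Phi=N$. To first order $w=u-N$. The chain rule gives
\begin{equation}\label{e:chain}
(Zu)\circ\Phi=ZN+\frac{\de_2N}{1+\de_2h}(h-x\cdot\nabla_xh),\qquad
(Ru)\circ\Phi=\frac{Rw}{1+\de_2h}\quad\text{if }RN=0 .
\end{equation}

Below, $r$ always denotes the distance from the singular set of the reference function $N$, and $|\de_2N|$ is comparable to $r^{1/2}$. We write $[w](X)$ for the scale-invariant $C^{2,1/2}$ norm of $w$ in $B_{r/10}(X)$. For a pair $F=(F_1,F_2)$, we write $[F]$ for the scale-invariant $C^{0,1/2}\times C^{1,1/2}$ norm of $(r^2F_1,rF_2)$. The notation $O(r^\sigma)$ refers to these norms. If $r^{-3/2}[w]$ is small, then wherever $N$ solves \eqref{e:main} the pull-back of $\cE(u)$ by $\Phi$ equals
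\begin{equation}\label{e:taylor}
L_Nw+O\big(r^{-3/2}[w]^2\big).
\end{equation}

\subsubsection*{The Jacobi operator of the corner}
Let $L_0:=L_v$ in the plane. Here $q=\sqrt3/(2r)$, so the separated Jacobi fields come from the eigenfunctions of $-\de_\theta^2$ with $\psi'=\pm\frac{\sqrt3}2\psi$ at $\theta=\pm\frac\pi3$. There is exactly one negative eigenvalue $-\beta^2$, given by $\beta\tanh\frac{\beta\pi}3=\frac{\sqrt3}2$, and zero is not an eigenvalue. The positive eigenvalues $\sigma^2$ solve
$$
\sigma\cot\tfrac{\sigma\pi}3=\tfrac{\sqrt3}2\quad\text{(odd case)},\qquad -\sigma\tan\tfrac{\sigma\pi}3=\tfrac{\sqrt3}2\quad\text{(even case)}.
$$
In $(0,3]$ the first equation has only the root $\frac12$, and the second has only one root $\nu$, the exponent of Grant \cite{Gr}. Since $\frac83\tan\frac\pi9>\frac{8\pi}{27}>\frac{\sqrt3}2$, we have $\frac83<\nu<3$. So the separated Jacobi fields of order between $-3$ and $3$ are
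\begin{equation}\label{e:modes}
\re(Ar^{i\beta})\,\psi_0(\theta),\qquad r^{\pm1/2}\sin\tfrac\theta2,\qquad r^{\pm\nu}\cos\nu\theta,
\end{equation}
where $A\in\mathbb C$ and $\psi_0$ is $\cosh\beta\theta$ normalized in $L^2$. The first of these has order $0$. Note that $\de_1v$ is a negative multiple of $r^{1/2}\sin\frac\theta2$.

Call $\sigma\in\R$ \emph{regular} if it is not the order of a separated Jacobi field. We use the following facts from the theory of conical points \cite{Ko,MP}. If $\sigma$ is regular, $L_0$ is an isomorphism from the functions that are $O(r^\sigma)$ on $K$ onto the pairs that are $O(r^\sigma)$. On data belonging to two such spaces, the two inverses differ by a combination of the separated Jacobi fields of intermediate order.

\begin{lemma}[Neck estimate]\label{l:neck}
Let $[\sigma_1,\sigma_2]$ consist of regular numbers. There are $\delta_1,C>0$ such that the following holds for every weight $\omega=k_1r^{\sigma_1}+k_2r^{\sigma_2}$ with $k_1,k_2>0$. Let $w$ be defined on $K\cap\{r_1\le r\le r_2\}$. Suppose that $[w]\le\omega$ where $r\le4r_1$ or $r\ge r_2/4$, and that
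$$
\sup\,[L_0w]/\omega\le1+\delta_1\sup\,[w]/\omega .
$$
Then $[w]\le C\omega$.
\end{lemma}

\begin{proof}
Cut $w$ off near both ends, obtaining $w'$. Split $L_0w'$ in two pieces at the radius where the two terms of $\omega$ are equal, and invert each piece with the weight that dominates on its support. The two inverses agree on compactly supported data, so the results add up to $w'$. Thus $\sup[w]/\omega\le C+C\delta_1\sup[w]/\omega$, and we take $C\delta_1\le\frac12$.
\end{proof}

\begin{lemma}[Structure of cones]\label{l:cones}
Every blow-up of a wave at a stagnation point is a cone. If $b$ is a cone in $\R^3$, its stagnation points other than $0$ form finitely many rays (possibly none), and $\de_2b<0$ on $\overline\Omega_b\cap\{x_2<0\}$. If one of the rays is the positive $y$-axis, then near $(0,1)$ the function $b$ is a graph over $v$ with profile $O(r^{8/3})$.
\end{lemma}

\begin{proof}
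If one blow-up were trivial, $W(u,0^+)$ would have its largest possible value, so all the limit surfaces would be $\eta\equiv0$. Then $\Omega_u$ would contain truncated circular cones arbitrarily close to a half-space. Comparison with the homogeneous positive harmonic function of such a cone gives $u(-t\mathbf e_2)\ge ct^{5/4}$, against (iii).

A planar cone is supported on a sector of opening $2\pi/3$, and its gradient has the same size on the two sides. By \eqref{e:main} and (iii) the sector is symmetric, so the cone is $v$.

Now let $(0,1)$ be a stagnation point of $b$. The blow-ups of $b$ there are cones independent of $y$, so they equal $v$. Hence the ray is isolated, and there are finitely many rays. On $\{y=1\}$, $b$ is a graph over $v$ with $[w]=o(r^{3/2})$. By \eqref{e:taylor} and homogeneity, $[L_0w]=o([w])$ as $r\to0$. We apply Lemma \ref{l:neck} with $\sigma_1=\frac32$, $\sigma_2=\frac83$, and let $r_1\to0$, $k_1\to0$. This gives $w=O(r^{8/3})$.

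Finally, $-\de_2b$ is harmonic, $\frac12$-homogeneous, positive on the smooth part of the surface and zero on the rays. The first Dirichlet eigenvalue of $\Omega_b\cap\de B_1$ is $\frac{15}4>\frac34$, so the maximum principle gives $-\de_2b>0$.
\end{proof}

\subsection{A Liouville theorem in the plane}

The almost-highest wave computed in \cite{LF} converges to the corner through the oscillating field in \eqref{e:modes}. We show that no planar wave can converge much faster.

\begin{proposition}\label{p:liouville}
Let $U$ be a wave in $\R^2$ which, outside a compact set, is a graph over $v$ with profile $w=O(r^{-1})$. Then $U=v$.
\end{proposition}

\begin{proof}
If $U$ has a stagnation point, the Weiss energy centered there tends to $W(v)$ both at $0$ and at infinity. Then $U$ is a horizontal translate of $v$, and the decay of $w$ forces $U=v$. So we suppose that $\eta_U<0$ everywhere and look for a contradiction. By \eqref{e:taylor}, $L_0w=O(r^{-7/2})$, and therefore
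\begin{equation}\label{e:B}
w=B\,r^{-\nu}\cos\nu\theta+O(r^{-3})\qquad\text{for some }B\in\R .
\end{equation}

\noindent\textbf{Step 1: $B\neq0$.} Let $k:=\nu-\frac12\in(2,\frac52)$ and let $\xi$ be the holomorphic vector field $z^k$. The field $e\,\xi-2(\xi\cdot\nabla U)\nabla U$ has no flux through the free surface, and its divergence is
$$
\dv(-x_2\xi)=r^k\,G(\theta),\qquad G(\theta):=\cos k\theta+2k\cos\theta\cos(k-1)\theta .
$$
The same is true for $v$. If $B=0$, the fluxes of the two fields through $\de B_t$ differ by $O(t^{k+2-9/2})$, which tends to $0$. Hence
\begin{equation}\label{e:moment}
\lim_{t\to\infty}\int_{B_t}\big(\mathbf 1_{\Omega_U}-\mathbf 1_K\big)\,r^kG(\theta)=0 .
\end{equation}
Now $G$ is even and $G(\frac\pi3)=\frac{\sqrt3}2\cos\frac{\nu\pi}3+\nu\sin\frac{\nu\pi}3=0$. On $[0,\frac\pi k]$ the function $G=(1+k)\cos k\theta+k\cos(k-2)\theta$ is strictly decreasing. On $[\frac\pi k,\frac\pi2]$ both $\cos k\theta$ and $\cos(k-1)\theta$ are negative. So $G>0$ in $K$, and $G<0$ in the part of the lower half-plane outside $\overline K$. Then \eqref{e:moment} gives $\Omega_U=K$, which contradicts $\eta_U<0$.

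\smallskip
\noindent\textbf{Step 2: $U$ is even in $x_1$, and $\de_1U<0$ on $\overline\Omega_U\cap\{x_1>0\}$.} We use moving planes, as in \cite{Se,CS}. For $t>0$ let
$$
D_t(x):=U(2t-x_1,x_2)-U(x)\qquad\text{on }\overline\Omega_U\cap\{x_1>t\}.
$$
Fix $t_0>0$. We claim that below a depth depending on $t_0$ we have $D_t>0$ for all $t\ge t_0$. Indeed $\de_1v\le-cx_1|x_2|^{-1/2}$ in $K\cap\{x_1>0\}$. So at large depth $\de_1U<0$ on $\overline\Omega_U\cap\{x_1\ge t_0/2\}$, which proves the claim if $2t-x_1\ge t_0/2$. Otherwise $|2t-x_1|\le x_1-t_0$, and $D_t\ge ct_0^2|x_2|^{-1/2}-C|x_2|^{-1}>0$.

The rest of $\overline\Omega_U$ is compact, so $D_t>0$ for large $t$. Suppose that $D_t\ge0$ for some $t\geq t_0$. Then $D_t$ is harmonic and positive in $\Omega_U\cap\{x_1>t\}$, and $\de_1U<0$ on $\Omega_U\cap\{x_1=t\}$ by the Hopf lemma. The surface cannot touch its reflection in $\{x_1>t\}$, since there $D_t=|\nabla D_t|=0$ by \eqref{e:main}. Also $\eta_U'(t)\ne0$. Otherwise, differentiating \eqref{e:main} along the surface gives $\de_1U=\de_{12}U=0$ at $(t,\eta_U(t))$, so $D_t$ vanishes there with its first two derivatives, against Serrin's corner lemma \cite{Se}. Hence $t$ can be decreased down to $t_0$. Letting $t_0\to0$ and repeating the argument from the left proves Step 2.

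\smallskip
\noindent\textbf{Step 3: conclusion.} The function $ZU$ is an even Jacobi field of $U$. By \eqref{e:chain}, \eqref{e:B} and Step 1, a multiple $\phi$ of it satisfies $\phi=r^{-\nu}\cos\nu\theta+O(r^{-3})$. Far from the origin, $\phi$ is positive on the axis $\{x_1=0\}$ and negative on the surface. Let $D$ be the component of $\{\phi<0\}\subset\overline\Omega_U$ containing the right end of the surface.

Suppose that $D$ meets the axis. By symmetry, some arc in $\{\phi<0\}$ joins the two ends of the surface. Then $\phi<0$ on the whole boundary of the unbounded part of $\Omega_U$ cut out by this arc, and $\phi\to0$ at infinity. So $\phi\le0$ there, which is false on the axis.

Thus $D\subset\{x_1>0\}$, where the Jacobi field $\de_1U$ does not vanish. For $t>0$ the function $\phi_t:=(-\phi-t)_+\mathbf 1_D$ has compact support in $D$. We test the equation of $\de_1U$ with $\phi_t^2/\de_1U$, and that of $\phi$ with $\phi_t$, to get
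$$
\int_{\Omega_U}(\de_1U)^2\,\Big|\nabla\frac{\phi_t}{\de_1U}\Big|^2=\int_{\Omega_U}|\nabla\phi_t|^2-\int_{\de\Omega_U}q\,\phi_t^2=t\int_{\de\Omega_U}q\,\phi_t .
$$
The right-hand side tends to $0$ with $t$, since $q$ is bounded and $\phi$ is integrable on the surface. So $\phi$ is a nonzero multiple of $\de_1U$ in $D$. This is impossible, because $|\de_1U|$ grows along the surface while $\phi$ decays.
\end{proof}

\subsection{A \L ojasiewicz inequality with multipliers}

\begin{lemma}\label{l:loj}
Let $g\colon\R^k\to\R$ and $f\colon\R^k\to\R^\ell$ be analytic near $0$, with $g(0)=0$, $dg(0)=0$ and $f(0)=0$. There are $C>0$ and $\kappa\in(0,1)$ such that, for small $(p,a)\in\R^k\times\R^\ell$,
$$
|g(p)-a\cdot f(p)|\le C\,\Lambda^{1+\kappa},\qquad\text{where }\Lambda:=|dg(p)-2a\cdot df(p)|+|a|^2+|f(p)|^2 .
$$
\end{lemma}

\begin{proof}
Set $H:=g-a\cdot f$. By the \L ojasiewicz inequality \cite{Lo}, we may work in a closed ball in which $g$ vanishes at all its critical points. The function $t\mapsto\max\{|H|:\Lambda\le t\}$ is subanalytic, so it has a Puiseux expansion \cite{BM}. It is therefore enough to show that it is $o(t)$.

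If not, the curve selection lemma gives an analytic curve $(p(t),a(t))$ along which $\Lambda\to0$, $H\neq0$ and $|H|\ge c\Lambda$ for $t>0$. At $t=0$ we have $a=f=dg=0$, hence $H=0$. Moreover
$$
H'=(dg-2a\cdot df)[p']+(a\cdot f'-f\cdot a').
$$
If the pair $(a,f)$ vanishes to order $j$, the terms of order $2j-1$ cancel in the last bracket. So that bracket is $O(|a|^2+|f|^2)$, and $|H'|\le C\Lambda$. As $\Lambda$ is monotone for small $t$, we get $|H|\le Ct\Lambda$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{t:epi}}

Fix $\zeta\in C_c^\infty((1,2))$ with $\zeta\ge0$ and $\int\zeta\rho^3\,d\rho=1$, and set
$$
J(u):=\int_{\Omega_u}\zeta(\rho)\Big(|\nabla_Tu|^2-\frac{15\,u^2}{4\rho^2}-x_2\Big),\qquad d^2:=\int_{B_4\setminus B_{1/4}}(Ru)^2 .
$$
By \eqref{e:slice} and \eqref{e:weiss},
$$
4\big(W(u,1)-W(b)\big)\le J(u)-J(b),\qquad d^2\le C\big(W(u,4)-W(u,\tfrac14)\big).
$$
At a homogeneous $N$, the first variation of $J$ is
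\begin{equation}\label{e:firstvar}
\delta J(N)[w]=-2\langle\cE(N),\zeta w\rangle .
\end{equation}

Let $N_p$, $f$, $g$, $F_p^l$, $\chi_i$ and $\cK$ be given by Lemma \ref{l:LS} in the appendix, and let $\kappa$ be given by Lemma \ref{l:loj}. We consider a sequence of waves $u$ converging to $b$ together with their surfaces, and we omit the index. It suffices to prove that, along a subsequence,
\begin{equation}\label{e:goal}
J(u)-J(b)\le C\,d^{1+\kappa}.
\end{equation}
Indeed \eqref{e:epi} then follows by contradiction, with $1+\gamma=2/(1+\kappa)$.

Choose a linear map $\Pi$, given by integration against $\dim\cK$ functions in $C_c^\infty(\Omega_b\cap\de B_1)$, which is invertible on $\cK$. By the inverse function theorem there are $p\to0$ with $\Pi(u-N_p)=0$. We abbreviate
$$
N:=N_p,\qquad L:=L_N,\qquad f:=f(p),\qquad F:=\Delta N=\textstyle\sum_lf_lF^l_p .
$$
We work in $\cA:=\{\frac12\le\rho\le3\}$. Recall that $r$ is the distance from the rays of $N$; if there are none we put $r\equiv1$, and everything concerning the rays is void. When we look at one ray, we rotate it onto the positive $y$-axis. We write
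$$
Lw=L^Tw+\big(\rho^{-2}(R+4)Rw,\,0\big).
$$
The operator $L^T$ acts on each sphere separately, is symmetric there, and agrees with $L$ on homogeneous functions. Near a corner, after straightening the boundary, it differs from $L_0$ by terms of relative size $O(r^{7/6})$. This is because $N$ has profile $O(r^{8/3})$ over $v$.

\medskip
\noindent\textbf{Step 1: the size of the tubes.} Fix small constants $\delta,r_0>0$. Let $\lambda_0\ge0$ be the least number such that $u$ is a graph over $N$ in $\cA\cap\{r>\lambda_0\}$, with profile satisfying $[w]\le\delta r^{3/2}$. By smooth convergence $\lamb0 $ tends to $0$, and so does
$$
\eps:=\sup_{\cA\cap\{r\ge r_0/8\}}|w|+|f|+d .
$$
By \eqref{e:taylor},
\begin{equation}\label{e:eq}
Lw=-(F,0)+O\big(r^{-3/2}[w]^2\big)+O\big(|f|[w]\big),
\end{equation}
and the terms containing $F$ and $f$ are absent near the rays. Since $Ru$ is a Jacobi field of $u$, elliptic estimates and \eqref{e:chain} give
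\begin{equation}\label{e:Rw}
[Rw]\le Cd\,r^{-3/2},\qquad [Lw-L^Tw]\le Cd\,r^{-1/2}.
\end{equation}
So $[w]\le C\eps$ where $r\ge r_0/4$. If $\delta$ and $r_0$ are small, Lemma \ref{l:neck} applies on each sphere with $\sigma_1=-1$ and $\sigma_2=-\frac59$. Together with \eqref{e:Rw}, it gives
\begin{equation}\label{e:neck}
[w]\le C\big(\lambda_0^{5/2}r^{-1}+\eps\,r^{-5/9}\big)\qquad\text{for }r>\lambda_0 .
\end{equation}
(If $\lambda_0=0$, let the inner radius tend to $0$.)

We claim that $\lambda_0^{37/18}\le C\eps$. Suppose instead that $\eps\lambda_0^{-37/18}\to0$. The condition defining $\lambda_0$ fails at some point of $\cA$ with $\lambda_0/2\le r\le\lambda_0$. Let $X_0$ be the closest point on the ray, and consider
$$
U(X):=\lambda_0^{-3/2}u(X_0+\lambda_0X).
$$
We have $y\,\de_yu=Ru-Zu$, and $|Zu|\le Cr^{3/2}$ by (iii). Hence, on each fixed ball,
$$
\|\de_yU\|_{L^2}\le C(d\lambda_0^{-2}+\lambda_0)\to0 .
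$$
So a subsequence of $U$ converges to a planar wave. The same rescalings of $N$ converge to $v$. By \eqref{e:neck} the planar wave has profile $O(r^{-1})$ over $v$ at infinity, so it equals $v$ by Proposition \ref{p:liouville}. The convergence is smooth away from the axis, which contradicts the choice of $X_0$.

The claim and \eqref{e:neck} give
\begin{equation}\label{e:decay}
[w]\le C\eps\,r^{-5/9}\qquad\text{for }r\ge\lambda:=C\eps^{18/37}.
\end{equation}
If $\eps=0$, then $u=N$ and $f=0$, so $dg(p)=0$, $g(p)=0$ and \eqref{e:goal} holds. From now on $\eps>0$. We record that
\begin{equation}\label{e:small}
\lambda^5=o(\eps^2),\qquad \eps\lambda^{\frac83-\frac59}=o(\eps^2),\qquad r^{-3/2}[w]^2\,r^{8/3}\le C\eps^2r^{1/18}.
\end{equation}

For $t\ge32\lambda$ let $\chi^t$ be a $0$-homogeneous cut-off, equal to $0$ where $r\le t\rho/16$ and to $1$ where $r\ge t\rho/8$. Let $w^t:=\chi^tw$ and let $u^t$ be the graph over $N$ with profile $w^t$. Then $u^t=u$ where $r\ge t/2$, and $\|Ru^t\|_{L^2}\le Cd$ on the support of $\zeta$. We write $\tilde w,\tilde u$ when $t=32\lambda$.

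\medskip
\noindent\textbf{Step 2: the reduced gradient.} Define $a\in\R^\ell$ by $a_l:=\int\zeta F^l_pw$, so that $|a|\le C\eps$. We show that
\begin{equation}\label{e:grad}
|dg(p)-2a\cdot df(p)|\le C(\eps^2+d).
\end{equation}

Take $\varphi=\zeta\chi_i$ in \eqref{e:rot}. Near the rays, the integrand of $I_\varphi(u)$ is either zero or
$$
-2\rho^{-1}\zeta'\,Su\,Ru-\tfrac32\dv\big(\rho^{-1}\zeta'u^2\,Y\big).
$$
So $I_\varphi(u^s)=I_\varphi(u^s)-I_\varphi(u)=O(d)$ for each fixed small $s$. Since $F=0$ on the support of $\chi_i$, expanding the right-hand side of \eqref{e:rot} and using \eqref{e:Rw} gives
\begin{equation}\label{e:force}
\langle L^Tw^s,\zeta\chi_iSN\rangle=O_s(\eps^2+d).
\end{equation}
The same holds with $\tilde w$ in place of $w^s$. Indeed $\tilde w-w^s$ is supported where $\chi_iSN$ is a homogeneous Jacobi field.

Next let $\psi$ be homogeneous with $|\psi|\le Cr^{8/3}$. By \eqref{e:eq}, \eqref{e:Rw} and \eqref{e:small},
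\begin{equation}\label{e:regular}
\langle L^T\tilde w,\zeta\psi\rangle=-\int\zeta F\psi+O(\eps^2+d).
\end{equation}
Here the second estimate in \eqref{e:small} bounds the error produced by the cut-off, and the third bounds the nonlinear terms.

Let a dot denote the derivative with respect to a component of $p$. By Lemma \ref{l:LS}, $\dot N$ is the sum of such a $\psi$ and a combination of the $\chi_iSN$, and $L\dot N=(\dot F,0)$. By symmetry of $L^T$, \eqref{e:force} and \eqref{e:regular},
$$
-\int\zeta F\dot N+O(\eps^2+d)=\langle L^T\tilde w,\zeta\dot N\rangle=\int\zeta\dot Fw=a\cdot\dot f+O(\eps^2).
$$
Since $\dot g=-2\int\zeta F\dot N$ by \eqref{e:firstvar}, this proves \eqref{e:grad}. Lemma \ref{l:loj} now gives
\begin{equation}\label{e:reduced}
|g(p)-a\cdot f|\le C(\eps^2+d)^{1+\kappa}.
\end{equation}

\medskip
\noindent\textbf{Step 3: the energy of the tubes.} Near a ray define
$$
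\varphi_0(x,y):=\int_0^1t^2\,\zeta\big(|(tx,y)|\big)\,dt,\qquad\tau:=r^{-1}\de_r\varphi_0 .
$$
These functions are smooth, and they satisfy
$$
3\varphi_0+x\cdot\nabla_x\varphi_0=\zeta,\qquad 5\tau+r\de_r\tau=\zeta'/\rho .
$$
Fix a small $s$. Let $\varphi$ be $\varphi_0$ times a cut-off which equals $1$ for $r\le s$ and $0$ for $r\ge2s$. Set $\mathcal G:=J-\sum P_\varphi$, where this sum and those below run over the rays. Then $\mathcal G(u)=J(u)$ by \eqref{e:poho}.

In $\{r<s\}$ the density $e$ cancels from $\mathcal G$. Using the two equations above, one checks that the integrand there is
\begin{equation}\label{e:core}
-\frac{\zeta}{\rho^2}(Ru)^2-2\varphi_0(\de_yu)^2+2\de_y\varphi_0\,Zu\,\de_yu+2\tau(Zu)^2+\tfrac32\dv\Big(u^2\Big(\tau x-\frac{\zeta}{\rho^2}X\Big)\Big).
\end{equation}
The divergence plays no role when we compare two functions that agree in $\{r\ge s/2\}$. The rest of \eqref{e:core} is a quadratic form in $(Zu,Ru)$ with smooth coefficients. Since $|Zu|+|Z\tilde u|\le Cr^{3/2}$,
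$$
\mathcal G(u)=\mathcal G(\tilde u)+O(\lambda^5+d^2).
$$

To compare $\tilde u$ with $u^s$, we pull \eqref{e:core} back to $\Omega_N$ and expand to first order in the profile. By \eqref{e:chain}, the remainder is bounded pointwise by $C([w]^2+|Rw|^2)$. The linear term is $\delta\mathcal G(N)[\tilde w-w^s]$, which we read off \eqref{e:firstvar} and \eqref{e:poho}. Thus
$$
\mathcal G(\tilde u)=\mathcal G(u^s)-2\sum\langle L(\tilde w-w^s),\varphi ZN\rangle+O(\eps^2s^{8/9}+d^2).
$$
Now $ZN=O(r^{8/3})$. So \eqref{e:poho}, \eqref{e:taylor} and \eqref{e:small} give
$$
P_\varphi(u^s)=2\langle Lw^s,\varphi ZN\rangle+2\langle Lw^s,\varphi Zw^s\rangle+O(\eps^2s^{1/18})+O_s(\eps^3),
$$
while \eqref{e:eq} and \eqref{e:small} give
$$
\langle L\tilde w,\varphi ZN\rangle=O(\eps^2s^{1/18})+o(\eps^2).
$$
Adding up, we obtain
\begin{equation}\label{e:energy}
J(u)=J(u^s)-2\sum\langle Lw^s,\varphi Zw^s\rangle+O(\eps^2s^{1/18}+d^2)+o(\eps^2).
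\end{equation}
The constant in $O(\cdot)$ is independent of $s$, and $o(\cdot)$ refers to the sequence with $s$ fixed. Finally, by \eqref{e:firstvar},
\begin{equation}\label{e:outer}
J(u^s)-J(b)=g(p)-2a\cdot f+\tfrac12\delta^2J(N)[w^s,w^s]+O_s(\eps^3).
\end{equation}

After passing to a subsequence, we are in one of two cases.

\medskip
\noindent\textbf{Case 1: $\eps\le Cd$.} Fix $s$. By \eqref{e:energy} and \eqref{e:outer},
$$
J(u)-J(b)\le g(p)-a\cdot f+Cd^2,
$$
and \eqref{e:goal} follows from \eqref{e:reduced}.

\medskip
\noindent\textbf{Case 2: $d=o(\eps)$.} By \eqref{e:decay} we may assume that $f/\eps\to\bar f$, and that $w/\eps\to\bar w$ in $C^2$ away from the rays. Put $\bar F:=\sum_l\bar f_lF_0^l$. By \eqref{e:eq} and \eqref{e:Rw}, $\bar w$ is homogeneous and
$$
L_b\bar w=-(\bar F,0),\qquad\bar w=O(r^{-5/9}),\qquad\Pi\bar w=0,\qquad(\bar w,\bar f)\ne(0,0).
$$
At the $i$-th corner of the link, $L_0\bar w=O(r^{7/6-5/9})=O(r^{3/5})$. So \eqref{e:modes} gives
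$$
\bar w=c_i\,r^{-1/2}\sin\tfrac\theta2+\re(A_ir^{i\beta})\psi_0+c_i'\,r^{1/2}\sin\tfrac\theta2+O(r^{3/5}).
$$
Up to $O(r^{5/3})$, $Sb$ is a nonzero multiple of $r^{1/2}\sin\frac\theta2$. Dividing \eqref{e:force} by $\eps$ gives $\langle L_b(\chi^s\bar w),\zeta\chi_iSb\rangle=0$. As $s\to0$ the left-hand side tends to a nonzero multiple of $c_i$, so $c_i=0$.

Suppose that all the $A_i$ vanish. After subtracting a combination of the $\chi_iSb$, the field $\bar w$ is $O(r^{3/5})$, and hence $O(r^{8/3})$ by Lemma \ref{l:neck}. Then Lemma \ref{l:LS}(iv) gives $\bar f=0$ and $\bar w\in\cK$. Since $\Pi\bar w=0$, we get $\bar w=0$, a contradiction. Therefore
$$
\textstyle\sum_i|A_i|^2>0 .
$$

Let $\bar w^s:=\chi^s\bar w$. We have $L_b\bar w^s=-(\bar F,0)+T_s$, where $T_s$ is supported in $\{s/32\le r\le s/2\}$. As $\bar w^s$ is homogeneous, differentiating \eqref{e:firstvar} gives
$$
\tfrac12\delta^2J(b)[\bar w^s,\bar w^s]=-\langle L_b\bar w^s,\zeta\bar w^s\rangle=\lim\frac{a\cdot f}{\eps^2}-\langle T_s,\zeta\bar w^s\rangle .
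$$
So \eqref{e:energy} and \eqref{e:outer} yield
\begin{equation}\label{e:limit}
\limsup\frac{J(u)-J(b)-g(p)+a\cdot f}{\eps^2}\le-\big\langle T_s,\ \zeta\bar w^s+2\varphi_0Z\bar w^s\big\rangle+Cs^{1/18}.
\end{equation}

We now let $s\to0$. Since $\varphi_0=\zeta/3+O(r^2)$, the second entry of the pairing is $\frac23\zeta\,r\de_r\bar w^s$ to leading order. Only the oscillating part of $\bar w$ survives in the limit. Near the $i$-th ray this part of $\bar w^s$ is $y^{3/2}\alpha(t)\psi_0(\theta)$, where $t=\log(r/y)$. Here $\alpha(t)$ vanishes for very negative $t$ and equals $\re(A_ie^{i\beta t})$ outside the cut-off region. Its contribution to the pairing is
$$
\frac23\int\zeta y^3\,dy\int(\alpha''+\beta^2\alpha)\,\alpha'\,dt=\frac13\big(\alpha'^2+\beta^2\alpha^2\big)\Big|_{\text{outside}}=\frac{\beta^2}3|A_i|^2 .
$$
So the right-hand side of \eqref{e:limit} tends to $-\frac{\beta^2}3\sum_i|A_i|^2<0$. Hence, for some $c>0$ and far along the sequence,
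\begin{equation}\label{e:gain}
J(u)-J(b)\le g(p)-a\cdot f-c\,\eps^2 .
\end{equation}
By \eqref{e:reduced}, the right-hand side is at most $Cd^{1+\kappa}+C\eps^{2+2\kappa}-c\eps^2\le Cd^{1+\kappa}$. This proves \eqref{e:goal}.\qed

\subsection{The case of the wedge}
Let $b=v$. We compute $\cK$ by expanding a homogeneous Jacobi field of size $O(r^{1/2})$ in the eigenfunctions of $-\de_\theta^2$. Each coefficient solves a Legendre equation in the latitude. The coefficient of $\psi_0$ vanishes, because a nonzero solution does not tend to $0$ at the poles. For an eigenvalue $\sigma^2>0$, a solution which is bounded at both poles exists only if $\frac32-\sigma$ is a nonnegative integer. This leaves $\sigma=\frac12$ and the field $y\,\de_1v$, which is $\pm Sv$.

So $\cK$ is one-dimensional, and the family $N_p$ consists of the rotations of $v$. In particular $f\equiv0$ and $g\equiv0$. Case 1 then gives $J(u)-J(b)\le Cd^2$, and \eqref{e:gain} gives $J(u)-J(b)\le0$. This is \eqref{e:epi} with $\gamma=0$.\qed

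\section{Uniqueness of the blow-up and applications}\label{s:uniq}

We now iterate Theorem \ref{t:epi} across scales. This part of the argument is standard, and we follow \cite{Si83,ESV1,CV}.

\subsection{Proof of Theorem \ref{t:uniq}}
Let $b$ be a blow-up at $0$; it is a cone by Lemma \ref{l:cones}. The function $E(\rho):=W(u,\rho)-W(b)$ decreases to $0$ as $\rho\to0$. We write $\|\cdot\|$ for the norm of $L^2(\de B_1)$. By \eqref{e:weiss} and the Cauchy--Schwarz inequality,
\begin{equation}\label{e:osc}
\|u_\rho-u_{\rho'}\|^2\le\log(\rho/\rho')\,\big(E(\rho)-E(\rho')\big)\qquad\text{for }\rho'<\rho .
\end{equation}
Every blow-up is a cone, and so is determined by its trace on $\de B_1$. By compactness there is $\delta_2>0$ such that $u_\rho$ satisfies the hypothesis of Theorem \ref{t:epi} whenever $\rho\le\delta_2$ and $\|u_\rho-b\|\le\delta_2$.

\medskip
\noindent\textbf{Step 1: one scale.} Let $\rho_k:=16^{-k}\rho_0$ and $E_k:=E(4\rho_k)$, where $\rho_0\le\delta_2$ is so small that $E_0\le1$. If $\|u_{\rho_k}-b\|\le\delta_2$, then \eqref{e:epi} gives
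\begin{equation}\label{e:rec}
E_{k+1}^{1+\gamma}\le C\,(E_k-E_{k+1}).
\end{equation}
With $\mu:=\frac{1-\gamma}2$, this implies
\begin{equation}\label{e:sum}
(E_k-E_{k+1})^{1/2}\le C\,\big(E_k^\mu-E_{k+1}^\mu\big).
\end{equation}
Indeed \eqref{e:sum} is clear if $E_{k+1}\le E_k/2$. Otherwise it follows from \eqref{e:rec} and the inequality $E_k^\mu-E_{k+1}^\mu\ge\mu E_k^{\mu-1}(E_k-E_{k+1})$.

\medskip
\noindent\textbf{Step 2: uniqueness.} Suppose that $\|u_{\rho_k}-b\|\le\delta_2$ for all $k<j$. By \eqref{e:osc} and \eqref{e:sum},
$$
\|u_{\rho_j}-u_{\rho_0}\|\le C\sum_{k\le j}(E_k-E_{k+1})^{1/2}\le CE_0^\mu .
$$
Since $b$ is a blow-up, we can choose $\rho_0$ with $\|u_{\rho_0}-b\|+CE_0^\mu\le\delta_2$. By induction, \eqref{e:rec} and \eqref{e:sum} then hold for every $k$. So $u_\rho$ is Cauchy in $L^2(\de B_1)$, its limit is $b$, and
$$
\|u_\rho-b\|\le CE_k^\mu\qquad\text{for }\rho\le\rho_k .
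$$

\noindent\textbf{Step 3: the rate.} If $\gamma>0$, \eqref{e:rec} gives $E_k\le Ck^{-1/\gamma}$, and this proves \eqref{e:rate}. If $\gamma=0$, it gives geometric decay of $E_k$, and hence the power rate.\qed

\subsection{Proof of Corollary \ref{c:surface}}
By compactness and Theorem \ref{t:uniq}, $\eta_b$ is the only limit of the rescaled surfaces. If $X_j\to0$ are nonzero stagnation points of $u$, every limit of $X_j/|X_j|$ is a stagnation point of $b$ on $\de B_1$. By Lemma \ref{l:cones} there are finitely many of these.\qed

\appendix
\section{Lyapunov--Schmidt reduction with corners}

We adapt the reduction of \cite{Si83} (see also \cite[Appendix A]{ESV1}) to a link with corners. Since we forbid the oscillating fields, the problem is overdetermined, and so $f$ is not simply the gradient of $g$.

Let $b$ be a cone in $\R^3$ with $m$ singular rays. Let $\chi_1,\dots,\chi_m$ be $0$-homogeneous cut-offs, where $\chi_i$ equals $1$ near the $i$-th ray and is supported close to it. Let $\mathcal X$ be the space of $\frac32$-homogeneous functions on $\overline\Omega_b$ of the form
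$$
w-\sum_i\xi_i\chi_iSb,\qquad\xi\in\R^m,\quad w=O(r^{8/3})\text{ on the link}.
$$
We set $\cK:=\mathcal X\cap\ker L_b$.

\begin{lemma}\label{l:LS}
The space $\cK$ is finite-dimensional. For $p$ near $0$ in $\cK$ there are $\frac32$-homogeneous functions $N_p$, with $N_0=b$ and $\de_pN_p|_{p=0}$ equal to the inclusion of $\cK$ in $\mathcal X$, such that the following hold.
\begin{itemize}
\item[(i)] $N_p$ satisfies the boundary condition in \eqref{e:main}, and $\Delta N_p=\sum_{l=1}^\ell f_l(p)F_p^l$. The functions $F^l_p$ are $(-\frac12)$-homogeneous, depend smoothly on $p$, and vanish near the surface and near the supports of the $\chi_i$.
\item[(ii)] $f(p)$ and $g(p):=J(N_p)-J(b)$ are analytic, with $f(0)=0$, $g(0)=0$ and $dg(0)=0$.
\item[(iii)] Near each of its $m$ rays, $N_p$ is a graph over a wedge with profile $O(r^{8/3})$. Each derivative of $N_p$ in $p$ is a combination of the $\chi_iSN_p$ plus a term $O(r^{8/3})$. These bounds are uniform in $p$.
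\item[(iv)] If $w\in\mathcal X$ and $L_bw=(\sum_lc_lF^l_0,0)$, then $c=0$.
\end{itemize}
Moreover, every cone parametrized by \eqref{e:param} below with $(\xi,w)$ small is one of the $N_p$, and $f(p)=0$ for it.
\end{lemma}

\begin{proof}
Let $T_\xi(X)$ be the rotation of $X$ about the vertical axis by the angle $\sum_i\xi_i\chi_i(X)$. For small $(\xi,w)$ define a homogeneous function $N$ by
\begin{equation}\label{e:param}
N\circ\Psi=b,\qquad\Psi(X):=T_\xi(X)-\frac{w(X)}{\de_2b(X)}\,\mathbf e_2 .
\end{equation}
Let $\mathcal F(\xi,w)$ be the pull-back of $\cE(N)$ by $\Psi$. It is given pointwise by an analytic expression in $\Psi$ and $D\Psi$, affine in $D^2\Psi$. Near the rays $T_\xi$ is a rigid rotation, so there $\mathcal F$ does not depend on $\xi$ and has the form \eqref{e:taylor}. Hence $\mathcal F$ is analytic from a neighborhood of $0$ in $\mathcal X$ to the space of pairs that are $O(r^{8/3})$. Also $\mathcal F(0)=0$ and $D\mathcal F(0)=L_b$.

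Since $\frac83$ is regular, $L_b$ is Fredholm between these spaces, and its range is the annihilator of a finite-dimensional space of Jacobi fields \cite{Ko,MP}. By unique continuation, none of these fields, except zero, vanishes on an open subset of the link. So the range has a complement spanned by pairs $(F^l_0,0)$, $l=1,\dots,\ell$, whose supports are as in (i). This gives (iv).

By the analytic implicit function theorem, the small solutions of
$$
\mathcal F(\xi,w)=\Big(\sum_lf_lF_0^l,\,0\Big)
$$
form an analytic manifold. It is parametrized by $p\in\cK$ and tangent to $\cK\times\{0\}$ at $0$. These solutions are smooth away from the rays by elliptic regularity. With $F^l_p:=F^l_0\circ\Psi_p^{-1}$, we obtain (i) and the last assertion.

Property (iii) follows from Lemma \ref{l:cones} and the formula $\dot N\circ\Psi=-(\nabla N\circ\Psi)\cdot\dot\Psi$. Finally, by homogeneity $J(N_p)$ is an integral over the link of $N_p$. Pulled back to the link of $b$, its integrand is analytic in $(\Psi_p,D\Psi_p)$, so $g$ is analytic. The identity $dg(0)=0$ follows from \eqref{e:firstvar}.
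\end{proof}

\end{document}
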